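# On the Faber–Zagier Relations and the Gorenstein Conjecture of Faber

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pandharipande and Pixton conjectured that the Faber–Zagier relations span all relations among the $\kappa$-classes on $\mathcal M_g$. In this paper we prove this conjecture in every degree $d\le g/2$, and show that $H^{2d}(\mathcal M_g;\mathbb Q)$ is tautological for $2d<g$. As a consequence, the tautological ring of $\mathcal M_g$ is Gorenstein if and only if $g\le 23$.

## 1. Introduction

Let $\mathcal M_g$ be the moduli space of smooth complex curves of genus $g\ge 2$. Its tautological ring $R^*(\mathcal M_g)$ is the subring of the rational Chow ring generated by the classes $\kappa_i$. This ring vanishes above degree $g-2$ and is one-dimensional in degree $g-2$ (see [L1] and [F]). Faber conjectured in [F] that it is Gorenstein, i.e. that the pairings
$$R^d(\mathcal M_g)\times R^{g-2-d}(\mathcal M_g)\longrightarrow R^{g-2}(\mathcal M_g)$$
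are perfect. He verified this for $g\le 23$.

Faber and Zagier proposed an explicit family of relations, which will be recalled in Section 2.1. These relations were proved by Pandharipande and Pixton [PP], who conjectured that there are no others. For general $g$ this is known when $d\ge g-2$, and in the stable range $d\le g/3$, where there are no relations (see [H] and [B]). Recently Pixton [P2] showed by a computer search that $R^*(\mathcal M_{25})$ is not Gorenstein. He reports that the same search succeeds for $g=27,29$ and fails for $g=24,26,28,30$, and he leaves open the problem of finding all genera in which Faber's conjecture holds.

The main result of this paper is the following.

**Theorem 1.1.** *If $2d\le g$, the Faber–Zagier relations span all relations of degree $d$ among the $\kappa$-classes, both in $R^d(\mathcal M_g)$ and in $H^{2d}(\mathcal M_g;\mathbb Q)$. If $2d<g$, the cycle map $R^d(\mathcal M_g)\to H^{2d}(\mathcal M_g;\mathbb Q)$ is an isomorphism.*

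This range goes past the middle degree $(g-2)/2$, which is enough to decide Faber's conjecture in every genus.

**Theorem 1.2.** *The ring $R^*(\mathcal M_g)$ is Gorenstein if and only if $g\le 23$.*

For $g\le 23$ this is Faber's computation. For $g=24,26,28$ we combine Theorem 1.1 with previously computed ranks of explicit matrices. The other cases use no machine computation.

The proof is topological. Galatius, Kupers and Randal-Williams [GKR] regard the chains on the mapping class groups as an $E_2$-algebra. They prove that multiplication by a class of genus $3$ and degree $2$ gives a secondary rational stability in a range of slope $4/5$. We extend this range to slope $1$, and we compute the limit.

The first step follows the principle, developed in [RW], that such ranges are governed by the diagonal of the bar construction. The second step uses the symmetry $\wedge^jV\cong\wedge^{2g-j}V$ of the cohomology of the Jacobian. The corresponding $\mathfrak{sl}_2$-action was used by Yin [Y], after Polishchuk, to produce tautological relations. We use the symmetry to bound their number.

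Section 2 contains the notation and the known results that we need. The two steps above are carried out in Sections 3 and 4. Theorem 1.1 is proved in Section 5 and Theorem 1.2 in Section 6.

## 2. Preliminaries

All chains, homology and cohomology have rational coefficients.

### 2.1. The Faber–Zagier relations

Set
$$A(t)=\sum_{n\ge0}\frac{(6n)!}{(3n)!(2n)!}t^n,\qquad B(t)=\sum_{n\ge0}\frac{(6n)!}{(3n)!(2n)!}\frac{6n+1}{6n-1}t^n .$$
An integer $w\ge0$ is *admissible* if $w\not\equiv2 \pmod 3$. Let $C_{3i}=t^iA$ and $C_{3i+1}=t^iB$. For each admissible $w>0$ take a variable $p_w$ of weight $w$, and put
$$\Psi=A+\sum_w p_wC_w,\qquad F=\exp(-\{\log\Psi\}),\qquad\text{where }\Big\{\sum f_it^i\Big\}=\sum f_i\kappa_it^i .$$
On $\mathcal M_{g,n}$ we use the Arbarello–Cornalba classes $\kappa_i$, so $\kappa_0=2g-2+n$.

Given a partition $\mu$ with admissible parts and admissible integers $a_1,\dots,a_n$, define
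$$\mathrm{FZ}^d_g(\mu;a_1,\dots,a_n)=\Big[F\prod_i C_{a_i}(\psi_it)\Big]_{t^dp^\mu}.$$
Its *excess* is $3d-g+1-|\mu|-\sum a_i$. We call this polynomial an *FZ relation* if the excess is even and positive. FZ relations vanish in $H^{2d}(\mathcal M_{g,n})$ by [PPZ]. For $n=0$ they are the Faber–Zagier relations, and they vanish in the Chow ring by [PP].

We also need the terms with one edge in the relations of [PPZ]. Let $g=g'+g''$ with $g',g''>0$. Let $j:\mathcal M_{g',2}\times\mathcal M_{g'',1}\to\overline{\mathcal M}_{g,1}$ be the gluing map, and let $Y$ be the union of its image with $\mathcal M_{g,1}$. For each FZ relation $\alpha$ on $\mathcal M_{g,1}$ there is a polynomial $b$ in the $\kappa$- and $\psi$-classes of the two factors such that
$$\alpha+j_*b=0\ \text{ in }H^*(Y),\qquad j^*\alpha-(\psi'+\psi'')\,b=\sum\alpha'\otimes\alpha''. \tag{1}$$
The second equation is an identity of polynomials, and in each term $\alpha'$ or $\alpha''$ is a multiple of an FZ relation.

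Indeed, the edge factor in [PPZ] shows that $j^*\alpha-(\psi'+\psi'')b$ is a combination of products
$$\mathrm{FZ}^{d'}_{g'}(\mu';a,a')\otimes\mathrm{FZ}^{d''}_{g''}(\mu'';a''),\qquad a'+a''=1 .$$
The two excesses are even and add up to the excess of $\alpha$, so one of them is positive.

### 2.2. The algebra of mapping class groups

Let $\Sigma_g$ be the oriented surface of genus $g$ with one boundary circle, and let $\Gamma_g$ be its mapping class group. Mapping classes always fix the boundary pointwise. The space $B\Gamma_g$ is the circle bundle over $\mathcal M_{g,1}$ with Euler class $\pm\psi$.

Boundary connected sum $\natural$ makes
$$\mathbf R=\bigoplus_{g\ge0}C_*(B\Gamma_g)$$
an $E_2$-algebra graded by genus [GKR]. We write $H_{g,k}$ for homology in genus $g$ and degree $k$. Let $\sigma\in H_{1,0}(\mathbf R)$ be the class of a point. The cone of multiplication by a class $x$ is denoted by $\mathbf R/x$.

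Let $\Lambda=\mathbb Q[s_1,s_2,\dots]$ with $\deg s_i=i$. For $z\in H_{2d}(\Gamma_g)$ put
$$\phi_z=\Big\langle\exp\Big(\sum s_i\kappa_i\Big),z\Big\rangle\in\Lambda_d .$$
The $\kappa$-classes are additive, so $\phi$ is a ring homomorphism. By the Madsen–Weiss theorem [MW], it identifies $H_*(\Gamma_\infty)$ with $\Lambda$.

The derived category of $\mathbf R$-modules is monoidal under the derived tensor product over $\mathbf R$ (see [Ma]). We denote this product by $\otimes$. Put $Q(M)=H(M\otimes\mathbb Q)$, so that $Q(M\otimes N)=Q(M)\otimes_{\mathbb Q}Q(N)$. For modules concentrated in non-negative genus, filtering one factor by genus shows that
$$H(M\otimes N)\text{ is a subquotient of }Q(M)\otimes_{\mathbb Q} H(N),\text{ and of }H(M)\otimes_{\mathbb Q} Q(N). \tag{2}$$

We recall the first homology of the mapping class group of a connected surface with non-empty boundary (see [Ko]). It vanishes in genus at least $2$. In genus $1$ the boundary twists $\theta_i$ form a basis. Every non-separating twist then has the class $\tau=\frac1{12}\sum\theta_i$. The twist about a separating curve has the class $\sum_{i\in I}\theta_i$, where $I$ is the set of boundary circles on its planar side.

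Let $\mathbf P$ be the $E_2$-algebra defined like $\mathbf R$, using surfaces $\Sigma_g$ with $n$ distinct unordered interior points, each with a tangent direction. It has a tridegree $(g,n,k)$. Gluing a copy of $\Sigma_1$ at each point gives an $E_2$-map $a:\mathbf P\to\mathbf R$, which is the identity on the subalgebra $\mathbf R\subset\mathbf P$.

Choose two simple closed curves on $\Sigma_1$ which meet transversally once, in a collar of the boundary. Let one point move on each curve, with directions given by a nowhere zero vector field. Remove a small disc around the collision from the torus of parameters. This gives a class
$$\omega\in H_{1,2,2}(\mathbf P/\sigma).$$
Since $H_1(\Gamma_2)=0$, the class $a(\omega)\in H_2(\Gamma_3,\Gamma_2)$ lifts to a class $\beta\in H_2(\Gamma_3)$, which we fix.

**Lemma 2.1.** *$\phi_\beta$ is a non-zero multiple of $s_1$.*

**Proof**: The class $\beta$ is the sum of a chain in the Torelli group and a chain in $\Gamma_2$. Up to sign, their common boundary is $T_0T_1^{-1}T_2^{-1}$. Here $T_1,T_2$ are the twists around the two glued handles and $T_0$ is the twist around both. In the closed surface of genus $2$ this element becomes $T^{-2}$, where $T$ is a separating twist.

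The signature cocycle represents a non-zero multiple of $\kappa_1$, and it vanishes on the Torelli group. In genus $2$ it is the coboundary of Meyer's function, whose value on $T$ is $\pm4/5$ (see [Mt]). Its value on $\beta$ is therefore $\pm8/5$. $\Box$

### 2.3. Twisted coefficients

Let $V=H_1(\Sigma_g)$, identified with its dual by the intersection form. Let $\pi:X\to B\Gamma_g$ be the universal bundle whose fibre is the interior of $\Sigma_g$, and let $X^m$ be its $m$-th fibre power. Let $e$ be the vertical Euler class. Let $v\in H^1(X;V)$ be the class which is the identity on the fibre and zero near the boundary.

Both classes extend to the bundle obtained by capping the boundary with a disc. If $D$ is the class of the centre of this disc, then $De=Dv=0$. Fibre integrals $\pi_!$ are taken on the capped bundle. For any coefficient system $W$ we have
$$H^*(X;W)=H^*(\Gamma_g;W)\oplus H^{*-1}(\Gamma_g;V\otimes W). \tag{3}$$
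The projection to the second summand is $\pm\pi_!(v\,\cdot)$. We need the following facts.

**(T1)** For fixed $i$ and $l$, the groups $H^i(\Gamma_g;V^{\otimes l})$ stabilize. The stable cohomology is free over $\mathbb Q[\kappa_1,\kappa_2,\dots]$. A basis is obtained by partitioning the $l$ factors into blocks, and multiplying together one class $\pi_!(e^bv^{\otimes a})$ with $a+b\ge2$ for each block of size $a$. See [L2], [Ka] and [MW].

**(T2)** On the fibre square of the capped bundle, the contraction $\langle v_1,v_2\rangle$ equals $\pm(\Delta-D_1-D_2)$, where $\Delta$ is the diagonal. See [KM].

**(T3)** Let $V_\mu$ be the irreducible symplectic representation of highest weight $\mu$. For each $i$ there is $g_0$ such that $H^i(\Gamma_g;V_\mu)=0$ for all $g\ge g_0$ and all $|\mu|>3i$. This follows from (T1) and the theorem of [MPPR] that the stable range does not depend on $\mu$.

## 3. Multiplication by $\beta$

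In this section we prove the following proposition.

**Proposition 3.1.** *The module $\mathbf C=\mathbf R/\beta\otimes\mathbf R/\sigma$ satisfies $H_{g,k}(\mathbf C)=0$ for $k<g$.*

We first study some auxiliary modules. Let $P$ be a connected planar surface with a distinguished boundary circle, called the *root*. The other boundary circles are called *holes*. Gluing along an interval in the root defines the $\mathbf R$-module
$$M_P=\bigoplus_g C_*(B\Gamma(P\natural\Sigma_g)).$$
Put $Z_g(P)=Q_{g,g}(M_P)$. Clearly $Z_0(P)=\mathbb Q$.

**Lemma 3.2.**

1. *The groups $Q_{g,k}(\mathbb Q)$ and $Q_{g,k}(M_P)$ vanish for $k<g$.*
2. *$Z_g(P)=0$ unless $g=0$ or $g=2$.*
3. *$Q_{g,g}(\mathbb Q)$ has dimension at most $1$ for $g=0,1,3,4$, and vanishes otherwise.*

**Proof**: *Step 1. Arc complexes.* Let $P^\bullet$ be obtained from $P$ by collapsing one hole to a puncture. The twist about this hole gives central extensions compatible with gluing. Hence there is a Gysin sequence
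$$Q_{g,k-1}(M_{P^\bullet})\to Q_{g,k}(M_P)\to Q_{g,k}(M_{P^\bullet}). \tag{4}$$

A *system* is an isotopy class of collections of arcs with disjoint interiors and connected complement. We use three kinds of arcs, with endpoints outside the gluing interval:

- (I) arcs in $\Sigma_g$ from a boundary point $b$ to another boundary point $b^*$;
- (II) arcs in $P^\bullet\natural\Sigma_g$ from a point $b$ on the root to the puncture;
- (III) arcs in $P^\bullet\natural\Sigma_g$ to the puncture, from $b$ or from a point $b'$ on a hole.

Consider the complex of systems of arcs joining two disjoint non-empty finite sets of boundary points. By a theorem of Harer, it is $(2g+r-3)$-connected, where $r$ is the number of boundary circles containing these points (see [H] and [W, Section 4]). Thus complex (I) is $(2g-2)$-connected.

Complexes (II) and (III) are retracts of the complexes in which the puncture is replaced by a boundary circle with one marked point. To get a section, represent all arcs by geodesics, cut off the cusp, and slide the endpoints to the marked point without crossing a fixed generic point of the horocycle. Hence these complexes are at least $(2g-1)$-connected.

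Give a system of $n$ arcs the degree $p=n$ in case (I), where we include the empty system. In the other cases we require $n\ge1$ and put $p=n-1$. Order the arcs by their initial germs. Taking homotopy orbits of the simplicial chains and summing over $g$ gives an $\mathbf R$-module $K$.

In case (I) there is a map $K\to\mathbb Q$, whose fibre has homology only where $g\ge1$ and $k\ge2g$. In the other cases there is a map $K\to M_{P^\bullet}$, whose cone has homology only where $k\ge2g+1$. By (2), these maps are surjective on $Q_{g,k}$ for $k\le g$, provided that part 1 is known for $\mathbb Q$. In case (I) we need it in genus $<g$, and in the other cases in genus $\le g$.

The orbit of a system is determined by its *type*, i.e. by the orders of the arcs at their endpoints. Suppose that the arcs meet $r$ boundary circles, counting the puncture, and that cutting along them turns these into $f$ circles. Cutting then lowers the genus by
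$$\gamma=(n+f-r)/2,\qquad\text{and}\qquad f\le n-r+2 .$$
By Shapiro's lemma, the type contributes to $K$ a module $M_{P'}$ shifted by genus $\gamma$ and degree $p$, where $P'$ is planar. Deleting an arc induces the map which glues back a strip.

We always have $\gamma\le p$. If equality holds, we call the type a *fan*. This happens exactly when the arcs have the same initial point and form a planar ribbon graph. There is one fan for each initial point and degree.

Write the arcs of a fan as $a_0,a_1,\dots$ and the resulting boundary circles as $F_0,\dots,F_p$, so that $a_i$ lies between $F_i$ and $F_{i+1}$. In cases (II) and (III) we put $F_{p+1}=F_0$. For fans starting at $b$, the root is $F_0$.

Filtering $K$ by $p$ gives a spectral sequence converging to $Q_{g,k}(K)$, with first page
$$\bigoplus_{\text{types}}Q_{g-\gamma,\,k-p}(M_{P'}). \tag{5}$$
Note that $\gamma>0$ if $p>0$. Part 1 now follows by induction on $g$. First use (I). Then use (II) and (4), with a second induction on the number of holes.

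For $k=g$ only fans contribute to (5), through the groups $Z_{g-p}(P')$. Also, $Z_g(P)$ injects into $Q_{g,g}(M_{P^\bullet})$ by (4).

*Step 2. Genus $1$ and $2$.* In case (II), the non-planar system of three arcs has $\gamma=1$, and all three of its faces are the fan of degree $1$. So the first differential $d^1$ hits the group $Z_0$ of that fan. Induction on the number of holes gives $Z_1(P)=0$. The same induction then shows that $\dim Z_2(P)$ is at most the number of holes.

Write $M_g$ and $\mathbf R_g$ for the parts of $M_P$ and $\mathbf R$ of genus $g$. In genus $2$, the bar complex computing $Q(M_P)$ is
$$M_2\longleftarrow (M_1\otimes_{\mathbb Q}\mathbf R_1)\oplus (M_0\otimes_{\mathbb Q}\mathbf R_2)\longleftarrow M_0\otimes_{\mathbb Q}\mathbf R_1\otimes_{\mathbb Q}\mathbf R_1 .$$
Since $H_1(M_2)=H_1(\mathbf R_2)=0$, we get a natural surjection
$$\delta:Z_2(P)\to H_1(M_1)/\mathbb Q\tau .$$
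The twists $\theta_i$ about the holes form a basis of the target. Hence $\delta$ is an isomorphism. Let $x_i=\delta^{-1}(\theta_i)$.

*Step 3. Two families of boundaries.*

(A) Add to a fan an arc joining two different boundary circles $F,F'$ of the cut surface. This does not change $\gamma$. Assume that deleting any other arc does not give a fan. On $Z_0$ and $Z_2$, the differential $d^1$ is then, up to sign, the map which splits one boundary circle into $F$ and $F'$. By naturality of $\delta$, its image contains $Z_0$ and every $x_i$ with $i\ne F,F'$. If neither circle is the root, the image also contains $x_F+x_{F'}$.

(B) Consider the fan of degree $p+1$ in case (I) or (II). Let $T$ be the twist about a curve enclosing exactly the holes $F_i$ and $F_{i+1}$ in its planar surface $P'$. The class
$$\nu=T-\theta_{F_i}-\theta_{F_{i+1}}$$
vanishes in genus $1$, so it is the boundary of a class in $Q_{1,2}(M_{P'})$. To find the faces of this class, we compute the images of $\nu$ modulo $\tau$ after gluing back a strip. By Section 2.2:

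- if the strip meets neither of the two holes, the image is $0$;
- if it meets exactly one, the image is minus the twist about the other;
- if it joins them, the image is minus the twist about the merged hole.

So the three faces deleting $a_{i-1},a_i,a_{i+1}$ each give $-x_{F_i}$, and the others give $0$. Their alternating sum is $\pm x_{F_i}$. Thus $x_{F_i}$ is a boundary for the fan of degree $p$, if $1\le i\le p$ in case (II), or $1\le i\le p-1$ in case (I).

*Step 4. Proof of part 2.* We use induction on $g\ge3$, and then on the number of holes. Fans of degree $0$ contribute nothing, and the other fans contribute only through $Z_0$ and $Z_2$.

Suppose that $P$ has one hole, and use (II). The groups $Z_2$ are killed by (B). For $p\ge3$, add to the fan an arc which comes first at $b$ and reaches the puncture between $a_1$ and $a_2$. Any subsystem containing this arc, one of $a_0,a_1$, and one of $a_2,\dots,a_p$ is non-planar. So (A) applies and kills $Z_0$.

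Suppose that $P$ has more holes, and use (III). Let $F'$ be the hole containing $b'$, and let $p\ge1$. For a fan starting at $b$, add an arc from $b'$ ending in $F_0$, or one ending in $F_1$. By (A), the first choice kills everything except $x_{F'}$, and the second kills $x_{F_1}+x_{F'}$. For a fan starting at $b'$, add an arc from $b$ ending in $F_0$, or one ending in $F_1$. Together these kill everything. Hence $Z_g(P)=0$.

*Step 5. Proof of part 3.* Use (I). For $p\ge2$, add to the fan an arc which starts before $a_0$ and ends just after $a_1$. It joins $F_0$ to $F_2$. Any subsystem containing this arc and one of $a_0,a_1$ is non-planar, so (A) kills everything except $x_{F_2}$. For $p\ge3$ this class is killed by (B).

Four classes remain. They are the groups $Z_0$ for $p=0,1$, the class $x_{F_1}$ for $p=1$, and the class $x_{F_2}$ for $p=2$. Their genera are $0,1,3,4$. $\Box$

**Proof of Proposition 3.1**: The map $\mathbf R\to H_{*,0}(\mathbf R)=\mathbb Q[\sigma]$ extends over $\mathbf R/\beta$. We first show that the extension is injective on $Q$.

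Let $\mathbf I$ be the fibre of $\mathbf R\to\mathbb Q[\sigma]$. We must show that $\beta$ is non-zero in $Q_{3,2}(\mathbf I)$. Since $\kappa_1$ vanishes in genus $2$ and on products of classes of degree $1$, Lemma 2.1 shows that $\beta$ is indecomposable in $H(\mathbf I)$. In the Künneth spectral sequence it could only be hit from $\mathrm{Tor}_2^{\mathbb Q[\sigma]}(H_{*,1}(\mathbf R),\mathbb Q)$, which is zero. This proves injectivity.

Tensoring with $\mathbf R/\sigma$ gives a map $\mathbf C\to\mathbb Q$ which is injective on $Q$. The module $\mathbf C$ has cells in bidegrees $(g,g)$ for $g=0,1,3,4$. By Lemma 3.2, the fibre $\mathbf F$ of this map has $Q_{g,k}(\mathbf F)=0$ if $k<g$ or $g=0$. Moreover $Q(\mathbf F)\to Q(\mathbf C)$ is zero.

Assume that the proposition holds in genus $<g$. By (2), the modules $\mathbf C\otimes\mathbf F$ and $\mathbf C\otimes\mathbf C$ have no homology in bidegree $(g,k)$ for $k<g$. Also, the map
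$$H_{g,g}(\mathbf C\otimes\mathbf C)\to H_{g,g}(\mathbf C\otimes\mathbb Q) \tag{6}$$
is surjective. Let $\bar{\mathbf C}$ be the cone of $\mathbf R\to\mathbf C$ and put $N=\bar{\mathbf C}\otimes\mathbf C$. We have an exact triangle
$$\mathbf C\to\mathbf C\otimes\mathbf C\to N\xrightarrow{\ \partial\ }\mathbf C[1].$$
By (2) again, $H_{g,k}(N)=0$ for $k<g$. So it remains to show that $\partial$ vanishes on $H_{g,g}(N)$.

All cells of $N$ have bidegrees of the form $(j,j)$. Since $H_{j,j-1}(\mathbf C)=0$ for $j<g$, the map $\partial$ is null on the cells of genus $<g$. Hence on $H_{g,g}(N)$ it factors through $Q_{g,g}(N)$.

Let $y\in H_{g,g}(N)$. By (6), we may subtract a class from $\mathbf C\otimes\mathbf C$ and assume that $y$ maps to zero in $\bar{\mathbf C}\otimes\mathbb Q$. Then $y$ comes from $\bar{\mathbf C}\otimes\mathbf F$. Since $Q(\mathbf F)\to Q(\mathbf C)$ is zero, $y$ maps to zero in $Q(N)$. Therefore $\partial y=0$. $\Box$

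## 4. Inverting $\beta$

Let $L=H(\mathbf R)[\beta^{-1}]$. Let $\mathsf k(w)$ be the number of partitions of $w$ into admissible parts, with $\mathsf k(w)=0$ for $w<0$.

**Proposition 4.1.** *The map $\sigma:L_{g-1,k}\to L_{g,k}$ is injective for even $k$ and surjective for odd $k$. The dimension of its cokernel for $k=2d$, plus the dimension of its kernel for $k=2d-1$, is at most $\mathsf k(3d-g)$.*

The little discs operad is rationally formal [Ta]. So a graded or filtered $E_2$-algebra has a functorial underlying commutative dg algebra with the same homology ring. We use these models in this section, and quotients are Koszul complexes.

Let $\rho\in H_{0,1,0}(\mathbf P)$ be the class of a point, and put
$$\mathbf P'=\big(\mathbf P/(\sigma,\rho)\big)[\omega^{-1},\beta^{-1}].$$
We have $a(\rho)=\sigma$, and $a(\omega)=\beta$ modulo $\sigma$. Hence $(\mathbf R/\sigma)[\beta^{-1}]$ is a retract of $\mathbf P'$.

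Define the *height* of the tridegree $(g,n,k)$ to be $h=3k-2g-2n$. It is enough to prove
$$H_{g,n,k}(\mathbf P')=0\ \text{ for odd }k,\qquad\dim H_{g,n,k}(\mathbf P')\le\mathsf k(h/2)\ \text{ for even }k. \tag{7}$$

### 4.1. A spectral sequence

Consider the Leray spectral sequence of the map from ordered configurations with directions to $X^n$, and take $S_n$-coinvariants. The corresponding filtration of $\mathbf P$ is compatible with the $E_2$-structure. Indeed, $\mathbf P$ is the fibrewise factorization homology of its genus $0$ part, and the filtration is induced by the Whitehead tower of that part.

By Totaro's description [To], which is local on the fibres, the $E_2$-page in cohomology is generated over $H^*(X^n)$ by classes $G_{ij}$ and $\vartheta_i$ of degree $1$. The classes $G_{ij}$ are supported on the diagonals and satisfy the Arnold relations. The differential is given by
$$dG_{ij}=\Delta_{ij},\qquad d\vartheta_i=e_i .$$
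The filtration degree $r$ is the number of factors $G_{ij}$ and $\vartheta_i$. Let $E$ be the dual page in homology. It is a dg algebra, and its differential raises $r$ by $1$.

To describe this page, put
$$\mathcal S=\bigoplus_{n\ge0}\Big(\mathbb Q[z]\otimes H^*\big(\mathrm{Conf}_n(\mathbb C)\times(S^1)^n\big)\Big)_{S_n},\qquad dG_{ij}=1,\quad d\vartheta_i=z .$$
The summands with $n\ge2$ are acyclic, since $dG_{12}=1$. Under disjoint union, $\mathcal S$ is a free graded commutative algebra over $\mathbb Q[z]$. Its generators are spanned by the monomials in which the $G_{ij}$ form a spanning tree.

Let $\xi$ be the generator with one point and no $\vartheta$. Let $U$ be the span of the other generators, which we call *labels*. The only label without a factor $\vartheta$ is $G_{12}$, because braid groups have no rational cohomology above degree $1$. We have
$$\mathcal S=\mathbb Q[z,\xi]\otimes\mathrm{Sym}(U),\qquad H(\mathcal S)=\mathbb Q[z]\oplus\mathbb Q\,\xi. \tag{8}$$

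The dual of $E$ is
$$\bigoplus_{g,m}\big(H^*(X^m)\otimes(\mathbb Q\xi\oplus U)^{\otimes m}\big)_{S_m}.$$
For $u\in U$, the element $du\in\mathcal S$ is a sum of terms $zu_1$ and $u_1u_2$. A term of the first kind multiplies by $e$ at the point carrying $u$. A term of the second kind doubles this point by the Gysin map of the diagonal.

Apply (3) to the points carrying $\xi$. It follows that $E$ is free over $\mathbb Q[\rho]$, and that $E/\rho$ is dual to
$$\bigoplus_{g,m}\big(H^*(X^m;\wedge^*V)\otimes U^{\otimes m}\big)_{S_m}. \tag{9}$$
The differential of (9) is the one just described, followed by the removal of each new point $i$ carrying $\xi$ by the map $\pm\pi_{i!}(v_i\wedge\cdot)$.

### 4.2. Computing its homology

In $E/\rho$, the classes $\sigma$ and $\omega$ generate $H_0(\Gamma_1;\wedge^0V)$ and $H_0(\Gamma_1;\wedge^2V)$ respectively. Contraction with the volume form gives an isomorphism $\wedge^jV\to\wedge^{2g-j}V$ compatible with boundary sum. It exchanges $\sigma$ and $\omega$ up to scalars. It also turns $v\wedge\cdot$ into the contraction $\iota_v$. We apply this isomorphism to (9) throughout this subsection.

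Inverting $\omega$ now means passing to stable homology. For a monomial
$$\Phi=z^b\eta^au_1\cdots u_m\in\mathcal C:=\mathbb Q[z,\eta]\otimes\mathrm{Sym}(U),$$
define a class $[\Phi]$ as follows. If $m\ge1$, push $e^bv^a$ forward along the small diagonal of $X^m$ and attach the labels $u_i$. If $m=0$ and $a+b\ge2$, put $[\Phi]=\pi_!(e^bv^a)$.

These classes are additive under boundary sum. By (T1) and (3), their products form a basis of the stable cohomology. Hence $(E/\rho)[\omega^{-1}]$ is the free graded commutative algebra over $\mathbb Q[\omega^{\pm1}]$ on generators dual to the $[\Phi]$.

Up to a unit, $\sigma$ is the generator dual to $[\eta^2]$. Let $\mathcal E$ be the quotient by $\sigma$, and let $c$ be the generator dual to $[\eta^3]$. If $u_i$ has degree $r_i$ and involves $n_i$ points, the generator dual to $[\Phi]$ has height
$$2(a+3b-3)+\sum_{i=1}^m(6+3r_i-2n_i). \tag{10}$$
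Thus $\omega$ and $c$ have height $0$, and the odd generator dual to $[G_{12}]$ has height $-1$. All other generators of $\mathcal E$ have positive height, with finitely many in each height. The tridegrees of $\omega$ and $c$ are $(1,2,2)$ and $(0,-3,-2)$.

**Lemma 4.2.** *The homology of $\mathcal E[c^{-1}]$ satisfies the bounds (7).*

**Proof**: Let $J$ be the ideal generated by all generators except $\omega$ and $c$. The differential takes values in $J$, since it raises $r$. By (10), the $J$-adic filtration is finite in each tridegree. So the homology is a subquotient of the free graded commutative algebra on $H(J/J^2)$ over $\mathbb Q[\omega^{\pm1},c^{\pm1}]$.

Using the gradings, we may put $\omega=c=1$. Let $\mathcal C'\subset\mathcal C$ be spanned by all monomials except $1,\eta,\eta^2,\eta^3,z$. The dual of $J/J^2$ consists of the formal sums
$$\exp([\eta^3])\,[\Phi],\qquad\Phi\in\mathcal C'.$$
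On $X$, (T2) gives $\iota_v[\eta^3]=3v^2$ and $\iota_v(v^a)=a\,e\,v^{a-1}$, up to a common sign. Therefore removing a point carrying $\xi$ acts on $\Phi$ by
$$\nabla=\pm\Big(z\frac{\partial}{\partial\eta}+3\eta^2\Big).$$

We must check this formula when the last point is removed, since the terms $D_i$ in (T2) may then contribute. Give $\eta$ the weight $1$ and $z$ the weight $3$, so that $\nabla$ has weight $2$. Before the last removal the polynomial has already been hit by $\nabla$ or multiplied by $z$, so it has weight at least $2$. Since $De=Dv=0$, the terms $D_i$ contribute only on the monomials $1$ and $\eta$. So they do not occur. We also see that the terms without labels in the image of the differential have weight at least $4$.

It follows that $\mathcal C'$ is a direct summand of the complex
$$\mathcal C=\mathcal S\otimes_{\mathbb Q[z,\xi]}\mathbb Q[z,\eta],$$
where $\xi$ acts by $\nabla$. The complementary summand is the part of $\mathbb Q[z,\eta]$ of weight at most $3$.

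The module $\mathbb Q[z,\eta]$ is free over $\mathbb Q[z,\nabla]$ with basis $1,\eta$. By (8), $H(\mathcal C)$ has the basis $\nabla1,\ \nabla\eta,\ z^b,\ z^b\eta$ with $b\ge0$. Hence $H(\mathcal C')$ has the basis
$$z^b\quad(b\ge2),\qquad z^b\eta\quad(b\ge1).$$
These classes have even degree. By (10), their heights are $2w$, where $w$ runs once through the positive admissible integers. $\Box$

**Proof of Proposition 4.1**: We first check that the spectral sequence still converges after inverting $\omega$. Consider the tridegrees $(g,n,k)$ obtained from a fixed one by adding large multiples of $(1,2,2)$. We claim that the first page of $\mathbf P/(\sigma,\rho)$ vanishes there for all $r$ above a fixed bound.

Use the original form of (9), and apply (3) to all points. A label with $y$ factors $\vartheta$ contributes $y+\varepsilon-1$ to $k-n$, where $\varepsilon\in\{0,1\}$ records whether it carries a factor $V$. This contribution is negative only for $G_{12}$ without $V$, which is odd and occurs at most once. So the terms are summands of
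$$H^i(\Gamma_g;\wedge^jV\otimes W),\qquad W=\mathrm{Sym}^sV\otimes V^{\otimes l},$$
with $i$ and $l$ bounded. Here $s$ counts the labels $G_{12}$ carrying $V$.

Every constituent $V_\mu$ of these coefficients has $\mu_1\ge s-l-1$. By (T3), we may therefore assume that $s$ is bounded. By (T3) again, only primitive summands of $\wedge^jV$ of degree at most some fixed $j_0$ contribute.

For $j_0\le j\le2g-j_0$, multiplication by a power of the symplectic form now identifies our group with the one for $j_0$ or $j_0+1$. This identification commutes with restriction to genus $g-1$. So by (T1), restriction is an isomorphism when $g$ and $2g-j$ are large. Finally, $2g-j\ge2g-n+r/2$, and $2g-n$ is fixed. This proves the claim.

By (10), the filtration degree in $\mathcal E$ is bounded in each height. So convergence persists after inverting $\beta$. The image of $\beta$ in $\mathcal E$ has $r=0$ and height $0$, so it is a scalar multiple of $\omega^3c^2$. Thus $\mathcal E[\beta^{-1}]$ is either $\mathcal E[c^{-1}]$ or zero. Lemma 4.2 now gives (7). $\Box$

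## 5. Proof of Theorem 1.1

### 5.1. Surfaces with boundary

Let $\mathcal J_m$ be the quotient of $\mathbb Q[p_1,p_3,p_4,\dots]$ by all monomials of weight at least $m$. Its dimension is $\sum_{w<m}\mathsf k(w)$. Define a ring homomorphism
$$\mathrm{ev}:\Lambda[s_1^{-1}]\to\mathcal J_m,\qquad s_i\mapsto-[\log\Psi]_{t^i}.$$
This makes sense because $\mathrm{ev}(s_1)$ has constant term $-60$.

**Lemma 5.1.** *The map $\mathrm{ev}$ is surjective on each homogeneous part $\Lambda[s_1^{-1}]_d$.*

**Proof**: It suffices to show that the elements $\mathrm{ev}(s_i/s_1^i)$ generate $\mathcal J_m$. This can be checked on tangent spaces at $p=0$. There it says that no non-trivial combination of the $C_w$ with $w>0$ lies in the span of $A$ and $tA'$.

Divide the coefficient of $t^n$ in each series by the corresponding coefficient of $A$. From $A$ and $tA'$ we get $1$ and $n$. From $C_w$ we get a rational function of $n$ whose largest pole is $(2w-1)/6$. These functions are linearly independent. $\Box$

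**Proposition 5.2.** *For $2d\le g$ there is an exact sequence*
$$H_{2d}(\Gamma_g)\xrightarrow{\ \phi\ }\Lambda_d\xrightarrow{\ \mathrm{ev}\ }\mathcal J_{3d-g}\longrightarrow H_{2d-1}(\Gamma_g)\longrightarrow0 .$$
*If $2d<g$, then $\phi$ is injective.*

**Proof**: Put $m=3d-g$. If $|\mu|<m$, then $\mathrm{FZ}^d_g(\mu;a)$ is an FZ relation for one choice of $a\in\{0,1\}$. Modulo $\psi$ it equals $\pm[F]_{t^dp^\mu}$. The part of $F$ involving $\kappa_0$ is the unit $(1-p_1)^{-\kappa_0}$. Hence $\ker(\mathrm{ev})\subset\Lambda_d$ is the annihilator of the FZ relations on $\mathcal M_{g,1}$ modulo $\psi$. In particular, $\mathrm{ev}\circ\phi=0$ for all $g$ and $d$.

Let $T_{g,k}=H_k(\Gamma_\infty,\Gamma_g)$, and let $T'=T[\beta^{-1}]$. By Proposition 4.1 and [MW], $T'$ vanishes in odd degrees. We also get an exact sequence
$$0\to L_{g,2d}\to\Lambda[s_1^{-1}]_d\to T'_{g,2d}\to L_{g,2d-1}\to0 .$$
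Summing the estimate of Proposition 4.1 over all genera greater than $g$ gives $\dim T'_{g,2d}\le\dim\mathcal J_m$. On the other hand, $\Lambda[s_1^{-1}]_d/L_{g,2d}$ surjects onto $\mathcal J_m$ by Lemma 5.1. Therefore
$$T'_{g,2d}\cong\mathcal J_m,\qquad L_{g,2d-1}=0. \tag{11}$$

Now consider the map of relative chain complexes which induces $\beta:T_{g,k}\to T_{g+3,k+2}$. Its cone is filtered by the parts of $\mathbf C$ of genus at least $g+4$. By Proposition 3.1, this cone has no homology in degrees $\le g+3$. Hence
$$T_{g,k}\cong T'_{g,k}\qquad\text{for }k\le g. \tag{12}$$
The proposition follows from the long exact sequence of the pair $(\Gamma_\infty,\Gamma_g)$. $\Box$

**Remark 5.3.** The odd homology in this range records linear dependencies among the FZ relations, and it need not vanish. For example, $\dim\mathcal J_5=8$ and $\dim\Lambda_5=7$, so $H_9(\Gamma_{10})\ne0$.

### 5.2. Closed surfaces

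**Proposition 5.4.** *If $2d\le g$, the FZ relations span the kernel of $\mathbb Q[\kappa,\psi]_d\to H^{2d}(\mathcal M_{g,1})$.*

**Proof**: Let $f$ be a linear form on $\mathbb Q[\kappa,\psi]_d$ which vanishes on the FZ relations. We show by induction on $d$ that $f$ is given by a homology class. The case $d=0$ is clear.

Multiplication by $\psi$ preserves FZ relations. So by induction, $f(\psi\,\cdot)$ is given by a class $z\in H_{2d-2}(\mathcal M_{g,1})$. Let $Sz\in H_{2d-1}(\Gamma_g)$ be the circle bundle over $z$.

It is enough to prove that $Sz=0$. Indeed, the Gysin sequence then gives a class $\tilde z$ with $\psi\cap\tilde z=z$. The form $f-\tilde z$ vanishes on the multiples of $\psi$ and on the FZ relations. By Proposition 5.2, it comes from $H_{2d}(\Gamma_g)$.

Represent all classes by cycles. By [MW] and (11), there are integers $n,N>0$ and chains $h,h'$ in $\mathbf R$ with
$$\partial h=Sz\cdot\sigma^n,\qquad\partial h'=\beta^N\cdot Sz .$$
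The class $[h]\in T_{g,2d}$ has boundary $Sz$. Its product with $\beta^N$ is represented by the absolute cycle $y=\beta^Nh-h'\sigma^n$.

We now allow nodal surfaces. We require them to be stable, except that the component containing the boundary may be a disc with one node. Boundary sum extends to these surfaces, and the $\kappa$-classes remain additive.

Pinching a curve parallel to the boundary fills $Sz$ by the disc bundle $Dz$. We obtain cycles
$$\bar h=h-Dz\cdot\sigma^n,\qquad\bar h'=h'-\beta^N\cdot Dz .$$
Since $y=\beta^N\bar h-\bar h'\sigma^n$, we have
$$\phi_y=\phi_\beta^N\phi_{\bar h}-\phi_{\bar h'}. \tag{13}$$

The cycle $\bar h'$ lies in the space $Y$ of Section 2.1, with $g'=3N$ and $g''=g$. It meets the boundary divisor in $\pm\beta^N\times z$. The $\psi$-class of the marked point vanishes on $\bar h'$, and $\psi'$ vanishes on $\beta^N$.

Let $\alpha$ be an FZ relation of degree $d+N$ on $\mathcal M_{g+3N,1}$, and let $b$ be as in (1). Let $\alpha_0$ and $b_0$ be obtained from $j^*\alpha$ and $b$ by evaluating the first factor on $\beta^N$. The second equation in (1) shows that $\alpha_0-\psi b_0$ is a combination of FZ relations on $\mathcal M_{g,1}$. Together with the first equation, this gives
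$$\langle\alpha,\bar h'\rangle=\pm\langle b_0,z\rangle=\pm f(\psi b_0)=\pm f(\alpha_0),$$
with a sign independent of $\alpha$.

Put $\phi_f=f(\exp\sum s_i\kappa_i)\in\Lambda_d$. The last equation says that $\phi_{\bar h'}$ and $\pm\phi_\beta^N\phi_f$ have the same image in $\mathcal J_{3d-g}$. By (11), (12) and (13), the class $[h]$ is therefore the image of $\phi_{\bar h}\mp\phi_f\in\Lambda_d=H_{2d}(\Gamma_\infty)$. Hence its boundary $Sz$ is zero. $\Box$

**Proof of Theorem 1.1**: Let $\pi:\mathcal M_{g,1}\to\mathcal M_g$ be the forgetful map. The formulas $\kappa_i=\pi^*\kappa_i+\psi^i$ and $\pi_*\psi^{i+1}=\kappa_i$ define $\pi^*$ and $\pi_*$ on polynomials. They give
$$\pi_*\big(\psi F\,C_a(\psi t)\big)=F\{C_a/\Psi\}=\begin{cases}-\partial F/\partial p_a,&a>0,\\ \kappa_0F+\sum_wp_w\,\partial F/\partial p_w,&a=0.\end{cases}$$
So $\pi_*(\psi\,\cdot)$ takes FZ relations to multiples of FZ relations.

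Suppose that a $\kappa$-polynomial $\alpha$ of degree $d\le g/2$ vanishes in $H^{2d}(\mathcal M_g)$. By Proposition 5.4, $\pi^*\alpha$ is a combination of FZ relations. Hence so is $(2g-2)\alpha=\pi_*(\psi\,\pi^*\alpha)$. Since these relations hold in the Chow ring, the first assertion follows, and the cycle map is injective.

If $2d<g$, then $H^{2d}(\Gamma_g)$ is spanned by $\kappa$-monomials, by Proposition 5.2. The Gysin sequence and induction on $d$ show that $H^{2d}(\mathcal M_{g,1})$ is spanned by monomials in the $\kappa_i$ and $\psi$. Applying $\pi_*(\psi\,\cdot)$ shows that the cycle map is surjective. $\Box$

## 6. Proof of Theorem 1.2

By Faber's computation, we only need to consider $g\ge24$.

For $g=24,26,28$ it has been computed that the Faber–Zagier relations of degree $g/2$ span a proper subspace of the kernel of the socle pairing. See [P1, Appendix A] and [P2, Sections 1, 2.2 and 3.2]. For example, for $g=24$ the two dimensions are $40$ and $41$. By Theorem 1.1, the pairing is degenerate in these genera.

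In all other cases we show that $\dim R^d>\dim R^{g-2-d}$ for $d=\lfloor g/2\rfloor$, where $R^d=R^d(\mathcal M_g)$.

### 6.1. Counting relations

Since $tC_w=C_{w+3}$, we have
$$\kappa_1t\,F=-\Big(\frac{\partial}{\partial p_3}+\sum_wp_w\frac{\partial}{\partial p_{w+3}}\Big)F .$$
Use this identity and induction on the number of parts of $\mu$. It follows that the FZ relations of degree $d$ lie in the span of two families: the relations whose partition has no part $3$, and $\kappa_1$ times the relations of degree $d-1$.

Put
$$G_4=\prod_{\substack{w\ge4\\ \text{admissible}}}\frac1{1-q^w},\qquad G=\frac{G_4}{(1-q^2)(1-q^3)},\qquad\Theta=\prod_{j\ge1}\frac1{1-q^{3j+2}} .$$
The number of relations in the first family is the coefficient of $q^{3d-g-1}$ in $(1+q+q^2)G$. The $\kappa$-monomials without $\kappa_1$ are counted by $\Theta G$. So for $2d\le g$, Theorem 1.1 gives
$$\dim R^d-\dim R^{d-1}\ \ge\ [\Theta G]_{q^d}-[(1+q+q^2)G]_{q^{3d-g-1}}. \tag{14}$$

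Let $N=\Theta-q^2-q^3-q^4$, and let $\Pi=\prod(1-q^w)$, where $w$ runs through $2,3,4,6,7,9,10$. Expanding, we get
$$\begin{aligned}\Pi={}&1-q^2-q^3-q^4+q^5+q^8+q^{10}+q^{11}+q^{13}-q^{14}-q^{15}-2q^{17}-q^{18}-q^{19}-q^{20}\\&+q^{21}+q^{22}+q^{23}+2q^{24}+q^{26}+q^{27}-q^{28}-q^{30}-q^{31}-q^{33}-q^{36}+q^{37}+q^{38}+q^{39}-q^{41}.\end{aligned}$$
The coefficient of $q^n$ in $\Theta$ is at least $1$ for $n\ge13$, and at least $2$ for $n=24$. Hence
$$N-\Pi=2q^{14}+2q^{15}+2q^{16}+3q^{17}+2q^{18}+3q^{19}+\cdots \tag{15}$$
has non-negative coefficients. So does $G\Pi$, which counts partitions into admissible parts that are at least $12$.

### 6.2. Odd genus

Let $g=2d+1$ with $d\ge12$. By (14),
$$\dim R^d-\dim R^{d-1}\ge[GN]_{q^d}=[G\Pi]_{q^d}+[G(N-\Pi)]_{q^d}.$$
The first term is positive for $d=12,13$. By (15), the second is positive for all $d\ge14$. Since $g-2-d=d-1$, the ring is not Gorenstein.

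### 6.3. Even genus

Let $g=2d$ with $d\ge15$. Add the inequalities (14) for $d$ and $d-1$. We find that $\dim R^d-\dim R^{d-2}$ is at least the coefficient of $q^d$ in
$$(1+q)\Theta G-(q+q^4)(1+q+q^2)G=(1+q)G\Pi+\Big(\sum_jy_jq^j-q\Big)G_4,$$
where
$$\sum_jy_jq^j=\frac{N-\Pi}{(1-q)(1-q^3)}.$$
By (15), the sequence $y_j$ is non-negative and non-decreasing, and
$$(y_{15},\dots,y_{19})=(4,6,11,15,20).$$
Write $G_4=\sum b_nq^n$. It remains to show that $b_{d-1}<\sum_jy_jb_{d-j}$.

List the parts of a partition counted by $b_{d-1}$ in decreasing order. Take the shortest initial segment whose sum is at least $14$. If $u_s$ is the number of possible segments with sum $s$, then
$$b_{d-1}\le\sum_{s\ge14}u_s\,b_{d-1-s}.$$
We have $u_s\le b_s$, and $(b_{14},\dots,b_{17})=(3,3,6,4)$. Deleting the last part of a segment also gives
$$u_s\le b_0+\dots+b_{13}=15 .$$
Hence $u_s<y_{s+1}$ for all $s\ge14$. The term $s=d-1$ makes the required inequality strict. Thus $\dim R^d>\dim R^{g-2-d}$, and Theorem 1.2 is proved. $\Box$

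## References

[B] S. Boldsen, *Improved homological stability for the mapping class group with integral or twisted coefficients*, Math. Z. 270 (2012).

[F] C. Faber, *A conjectural description of the tautological ring of the moduli space of curves*, in Moduli of Curves and Abelian Varieties, Aspects Math. E33, Vieweg, 1999.

[GKR] S. Galatius, A. Kupers, O. Randal-Williams, *$E_2$-cells and mapping class groups*, Publ. Math. IHÉS 130 (2019).

[H] J. Harer, *Stability of the homology of the mapping class groups of orientable surfaces*, Ann. of Math. 121 (1985).

[Ka] N. Kawazumi, *On the stable cohomology algebra of extended mapping class groups for surfaces*, Adv. Stud. Pure Math. 52 (2008).

[KM] N. Kawazumi, S. Morita, *The primary approximation to the cohomology of the moduli space of curves and cocycles for the stable characteristic classes*, Math. Res. Lett. 3 (1996).

[Ko] M. Korkmaz, *Low-dimensional homology groups of mapping class groups: a survey*, Turkish J. Math. 26 (2002).

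[L1] E. Looijenga, *On the tautological ring of $\mathcal M_g$*, Invent. Math. 121 (1995).

[L2] E. Looijenga, *Stable cohomology of the mapping class group with symplectic coefficients and of the universal Abel–Jacobi map*, J. Algebraic Geom. 5 (1996).

[Ma] M. Mandell, *The smash product for derived categories in stable homotopy theory*, Adv. Math. 230 (2012).

[MPPR] J. Miller, P. Patzt, D. Petersen, O. Randal-Williams, *Uniform twisted homological stability*, arXiv:2402.00354.

[Mt] Y. Matsumoto, *Lefschetz fibrations of genus two – a topological approach*, in Topology and Teichmüller Spaces, World Scientific, 1996.

[MW] I. Madsen, M. Weiss, *The stable moduli space of Riemann surfaces: Mumford's conjecture*, Ann. of Math. 165 (2007).

[P1] A. Pixton, *The tautological ring of the moduli space of curves*, Ph.D. thesis, Princeton University, 2013.

[P2] A. Pixton, *The tautological ring of $\mathcal M_{25}$ is not Gorenstein*, arXiv:2609.15949.

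[PP] R. Pandharipande, A. Pixton, *Relations in the tautological ring of the moduli space of curves*, Pure Appl. Math. Q. 17 (2021).

[PPZ] R. Pandharipande, A. Pixton, D. Zvonkine, *Relations on $\overline{\mathcal M}_{g,n}$ via 3-spin structures*, J. Amer. Math. Soc. 28 (2015).

[RW] O. Randal-Williams, *A chromatic approach to homological stability*, preprint, 2025.

[Ta] D. Tamarkin, *Formality of chain operad of little discs*, Lett. Math. Phys. 66 (2003).

[To] B. Totaro, *Configuration spaces of algebraic varieties*, Topology 35 (1996).

[W] N. Wahl, *Homological stability for mapping class groups of surfaces*, in Handbook of Moduli, Vol. III, International Press, 2013.

[Y] Q. Yin, *Cycles on curves and Jacobians: a tale of two tautological rings*, Algebr. Geom. 3 (2016).
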